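\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand\RR{\mathbb R}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cJ{\mathcal J}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\fm{\mathfrak m}
\newcommand\fs{\mathfrak s}
\newcommand\one{{\bf 1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Return to equilibrium for large data]
{Boltzmann equation without angular cutoff in the whole space:\\
return to equilibrium for arbitrary data of finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q20, 35B40, 82C40}
\keywords{Boltzmann equation, non-cutoff cross sections, renormalized solutions, large data, convergence to equilibrium}

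\begin{abstract}
We prove that the global weak solutions of the Boltzmann equation in $\RR^3$ with finite entropy relative to a Maxwellian converge to that Maxwellian in an $L^2$ norm over the whole space. No smallness, regularity or a priori bound is assumed. The result covers hard spheres and all inverse power laws softer than hard spheres, down to but excluding the Coulomb law, without angular cutoff. It answers the kinetic counterpart of Leray's question on the decay of weak solutions of the Navier--Stokes equations. We also show that no rate of convergence holds in this generality.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the large time behaviour of the Cauchy problem
\begin{equation}\label{1.1}
f_t+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=f_0,\qquad (x,v)\in\RR^3\times\RR^3 ,
\end{equation}
for a gas which is at rest at infinity, in the state $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Here
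$$
Q(g,f)=\int_{\RR^3}\int_{\mathbb S^2}B\,(g'_*f'-g_*f)\,d\sigma dv_*,\qquad
v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\,\sigma .
$$
Write $z=v-v_*$, and let $\theta$ be the angle between $z$ and $\sigma$. We take $B=|z|^\gamma b(\cos\theta)$, supported in $0\le\theta\le\pi/2$, and assume that on this interval
\begin{equation}\label{1.2}
0<b_0\le b(\cos\theta)\le b_1\theta^{-2-2s},\qquad 0<s<1,\quad -3<\gamma<2-2s .
\end{equation}
This includes hard spheres and the repulsive potentials $r^{1-p}$ for all $p>2$.

For small perturbations of $\mu$ the return to equilibrium is well understood. With cutoff it goes back to Ukai \cite{Uk}, see also \cite{Kaw}. Without cutoff, Alexandre, Morimoto, Ukai, Xu and Yang \cite[Theorem 1.4]{AMUXY} obtained decay rates for data which are small in a Sobolev space of order six, and Strain \cite{St} found the optimal rates for soft potentials. Bounded solutions of large amplitude have been treated under a smallness condition on the relative entropy \cite{DHWY,KK}. On the torus, Desvillettes and Villani \cite{DV} proved convergence for large solutions which stay uniformly smooth and positive, and Imbert and Silvestre \cite{IS} reduced this hypothesis to pointwise bounds on the macroscopic quantities when $0\le\gamma+2s\le2$. Such bounds are not known for general data.

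For general data one only has weak solutions, and the natural quantity is the relative entropy
$$
H_0=\int_{\RR^3}H(f_0)\,dx,\qquad H(f)=\int_{\RR^3}\Big(f\log\frac f\mu-f+\mu\Big)dv .
$$
Set $q=\sqrt{f'f'_*}-\sqrt{ff_*}$ and $D(f)=\iiint Bq^2\,d\sigma dv_*dv$, which is a lower bound for the entropy dissipation. If $b$ is integrable and $H_0<\infty$, then \eqref{1.1} has a global renormalized solution in the sense of DiPerna and Lions \cite{DL}, which satisfies the local conservation of mass and
\begin{equation}\label{1.3}
\int_{\RR^3}H(f(t))\,dx+\int_0^t\!\int_{\RR^3}D(f)\,dxdt'\le H_0 ,\qquad t\ge0 ;
\end{equation}
see \cite{Li2,GSR}. Solutions without cutoff are obtained by passing to the limit.

\begin{defi}\label{def}
Let $f_0\ge0$ and $H_0<\infty$. A function $f$ is an \emph{entropy solution} of \eqref{1.1} if it is weakly continuous from $[0,\infty[$ to $L^1_{loc}(\RR^6)$, $f(0)=f_0$, and $f$ is the limit in $L^1_{loc}([0,\infty[\times\RR^6)$ of a sequence $f_n$ with the following property. Each $f_n$ is a renormalized solution with datum $f_0$, satisfying \eqref{1.3} and the local conservation of mass, for a kernel $|z|^\gamma b_n$, where $b_n$ is integrable, $b_0\le b_n\le b$ and $b_n\to b$ a.e.
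\end{defi}

If $b$ is integrable one may take $f_n=f$, so that every renormalized solution with these two properties is an entropy solution. If $b\approx\theta^{-2-2s}$, the compactness theorem of Alexandre and Villani \cite{AV} shows that every sequence $f_n$ as above has a convergent subsequence, whose limit is a renormalized solution with defect measure. Their argument is local in $x$; see \cite{Ar,ASR} for the present setting. Thus entropy solutions exist for all data, and they are the solutions given by the standard construction.

On a bounded domain, compactness shows that such solutions approach Maxwellians along subsequences \cite{De,Li1}. This is the closest earlier work. In the whole space it gives information on bounded sets only, and it does not prevent a fixed part of the disturbance from surviving for ever in waves of growing length and vanishing amplitude. For the Navier--Stokes equations, Leray \cite{Le} asked whether this can happen, and the negative answer came fifty years later \cite{Ka,Ma,Sc,Wi}. For the Boltzmann equation there are further obstacles. The local conservation of momentum and of energy is not known for weak solutions, and the density is not known to be square integrable. To our knowledge the question has remained open, even for hard spheres. Our main result settles it.

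\begin{theo}\label{main}
Assume \eqref{1.2}. Let $f_0\ge0$ satisfy $H_0<\infty$, and let $f$ be any entropy solution of \eqref{1.1}.

\noindent{\bf 1)} For every $a>0$,
$$
\lim_{t\to\infty}\big\|\la v\ra^{-a}\big(\sqrt{f(t)}-\sqrt\mu\,\big)\big\|_{L^2(\RR^6)}=0 .
$$
Moreover $f-\mu=w_1+w_2$, where for every $\ell<2$
$$
\lim_{t\to\infty}\Big(\|e^{|v|^2/8}w_1(t)\|_{L^2(\RR^6)}+\|\la v\ra^\ell w_2(t)\|_{L^1(\RR^6)}\Big)=0 .
$$
In particular the mass density tends to $1$, and the momentum density to $0$, in $L^1(\RR^3)+L^2(\RR^3)$.

\noindent{\bf 2)} If $\gamma\ge0$, then $\|\sqrt{f(t)}-\sqrt\mu\|_{L^2(\RR^6)}\to0$ as $t\to\infty$.
\end{theo}

The rates of the perturbative theory have no counterpart in this class of data.

\begin{prop}\label{norate}
For every function $\epsilon(t)$ decreasing to $0$ there is a smooth datum with $\mu/2\le f_0\le3\mu/2$ and $H_0<\infty$ such that, for every $a\ge0$, all entropy solutions satisfy $\|\la v\ra^{-a}(\sqrt{f(t)}-\sqrt\mu)\|_{L^2(\RR^6)}\ge\epsilon(t)$ for large $t$.
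\end{prop}

\noindent{\bf Remark.}
{\it
1) If $f=\mu+\sqrt\mu\,\tilde g$, then $\sqrt f-\sqrt\mu=\tilde g/2$ to first order. So the norm in Theorem \ref{main} is the large data form of the norm used in \cite{AMUXY}.

2) Renormalized solutions need not be unique \cite{OA}. The theorem applies to all entropy solutions, and it does not require the defect measure of \cite{AV} to vanish.

3) We do not prove that the relative entropy itself tends to zero, nor that the solution becomes smooth. The theorem leaves open that some entropy remains in a vanishing amount of mass which is very fast or very concentrated.
}
\smallskip

Let us comment on the proof. We truncate $f$ at height one. The truncated fluctuation solves the free transport equation up to a source, and we bound this source, at each $(t,x)$, by $D+\sqrt{DH}$ plus a term which is linear in $q$. The linear term vanishes on collision invariants. Hence the conservation laws fail only by a term in $L^1_x$ which is square summable in time. In dimension three such a term is too weak to feed the long waves against their damping. The remaining waves are controlled by velocity averaging, together with a coercivity inequality which holds arbitrarily far from equilibrium.

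Several ingredients are borrowed. The use of $\sqrt f-\sqrt\mu$, of $q$ and of conservation defects comes from the theory of hydrodynamic limits \cite{BGL,GSR}. The splitting of the renormalized operator comes from \cite{ADVW,AV}. We also use the smoothing of the gain term \cite{Li1}, the averaging argument of \cite{GLPS} and compensating matrices \cite{SK,Kaw}. The separation of the low frequencies is modelled on \cite{Sc,Wi}.

Section \ref{S2} contains the estimates on the collision operator. Long waves are studied in Section \ref{S3} and the other waves in Section \ref{S4}. Theorem \ref{main} and Proposition \ref{norate} are proved in Section \ref{S5}.

{\bf Notations:} $B_R$ is the ball of radius $R\ge1$ about the origin, and $\|\cdot\|$ is the norm of $L^2(\RR^3_v)$. We fix $\chi\in C^\infty_0(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and put $\chi_R=\chi(\cdot/R)$. We write $[p]=p'+p'_*-p-p_*$, and $\cN$ is the span of $1,v_1,v_2,v_3,|v|^2$. Constants in $\lesssim$ and $\sim$ may depend on the constants in \eqref{1.2} and on fixed polynomials or test functions, and from Section \ref{S3} on also on $H_0$.

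\section{Estimates on the collision operator}\label{S2}

In this section $f=f(v)\ge0$, and $H=H(f)$ and $D=D(f)$ are finite. The kernel is $B=|z|^\gamma\tilde b$, with $\tilde b$ integrable and $b_0\le\tilde b\le b$. No constant depends on $\tilde b$. We write $D_0\le D$ for the value of $D$ when $\tilde b=b_0$.

\subsection{Preliminaries}
Fix a smooth concave function $\beta$ with $\beta(r)=r$ for $r\le1$ and $\beta'(r)=0$ for $r\ge2$. Set
$$
w=f-\mu,\qquad h=\sqrt f-\sqrt\mu,\qquad g=\beta(f)-\mu .
$$
Since $\mu<e^{-2}$, we have, for $K>1$,
\begin{equation}\label{2.1}
\|h\|^2\le H,\quad \int_{f>K}f\,dv\le\frac H{\log K},\quad |g|\lesssim\min\{1,|h|\},\quad |g-2\sqrt\mu\,h|\lesssim h^2 .
\end{equation}
Let $\delta=10^{-3}$ and $W=\{v:f\ge\mu e^{2+\delta|v|^2}\}$. This set contains $\{f\ge1\}$, and
\begin{equation}\label{2.2}
\begin{gathered}
h^2\sim w\sim f\ \text{ on }W,\qquad \int_W\la v\ra^2f\,dv\lesssim H,\\
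\sqrt f+\sqrt\mu\lesssim e^{-(1/4-\delta/2)|v|^2}\ \text{ off }W .
\end{gathered}
\end{equation}
It follows that $\int\la v\ra^2f\lesssim1+H$ and
\begin{equation}\label{2.3}
\int_{|v|>R}h^2\lesssim R^{-2}H+e^{-R^2/4},\qquad \int\la v\ra^2h^2\lesssim R^2H+e^{-R^2/4}.
\end{equation}

Put $k=\max\{1,\gamma+2s\}<2$ and $\Psi(z)=|z|^\gamma\one_{|z|\le1}+\la z\ra^k$. By \eqref{1.2},
\begin{equation}\label{2.4}
\int B\big(\theta^2+\min\{1,|z|^2\theta^2\}\big)d\sigma\lesssim\Psi(z),\qquad \int\la v\ra^{-6}\Psi(v-u)\,dv\lesssim\la u\ra^k .
\end{equation}
We shall use the change of variables $v\to v'$ of \cite{ADVW}. For fixed $v_*=u$ it reads
\begin{equation}\label{2.5}
\iint B\,F(v,v')\,d\sigma dv=\int|v-u|^\gamma\int_0^{\pi/2}\!\!\int_0^{2\pi}\frac{\tilde b\sin\theta}{\cos^{3+\gamma}(\theta/2)}F(v+y,v)\,d\vartheta d\theta\,dv ,
\end{equation}
where $y\perp v-u$ has length $|v-u|\tan(\theta/2)$ and azimuth $\vartheta$. Two consequences are the cancellation lemma
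\begin{equation}\label{2.6}
\iint B(F'-F)\,d\sigma dv=c\int|z|^\gamma F\,dv,\qquad 0\le c\lesssim1,
\end{equation}
and the bound
\begin{equation}\label{2.7}
\iint B\min\{1,|v'-v|^2\}\big(\one_{B_R}(v)+\one_{B_R}(v')\big)d\sigma dv\lesssim R^5\la v_*\ra^2 .
\end{equation}

\subsection{Upper bound for the renormalized operator}
For a test function $\varphi(v)$ let
$$
Q_\varphi=\int\beta'(f)Q(f,f)\varphi\,dv,\qquad \ell_\varphi=-\iiint B\sqrt{\mu\mu_*}\;q\,(\varphi'-\varphi).
$$
By symmetry $\varphi'-\varphi$ may be replaced by $[\varphi]/2$, so $\ell_p=0$ for $p\in\cN$. The Cauchy--Schwarz inequality gives, for every polynomial $p$,
\begin{equation}\label{2.8}
|\ell_\varphi|\lesssim\|\nabla\varphi\|_{L^\infty}\sqrt D,\qquad|\ell_p|\lesssim\sqrt D,\qquad|\ell_{p(1-\chi_R)}|\lesssim e^{-R^2/32}\sqrt D .
\end{equation}
For the last bound, note that the integrand vanishes unless $|v|^2+|v_*|^2\ge R^2/4$.

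\begin{prop}\label{upper}
If $\varphi\in C^2$ is supported in $B_R$, then
$$
|Q_\varphi-\ell_\varphi|\lesssim R^4\|\varphi\|_{C^2}\big(D+\sqrt{DH}+e^{-R^2/8}\sqrt D\,\big).
$$
\end{prop}

The point is that the right hand side is at most linear in the density, however large the density is. Write
$$
\eta=\beta'(f),\qquad m=\min\big\{\sqrt{ff_*},\sqrt{f'f'_*}\big\},\qquad \bar F=(F+F')/2 .
$$
Since $f\eta\le\min\{f,2\}$ and $f'f'_*\le2ff_*+2q^2$, the gain and loss parts of $Q_\varphi$ converge absolutely, also for $\varphi=1$. We exchange pre- and post-collisional velocities and use $f'f'_*-ff_*=q(2m+|q|)$. This gives
\begin{equation}\label{2.9}
\begin{aligned}
Q_\varphi=&-\frac12\iiint Bq|q|(\eta'\varphi'-\eta\varphi)-\iiint Bq\,m\bar\eta\,(\varphi'-\varphi)\\
&-\iiint Bq\,m\bar\varphi\,(\eta'-\eta).
\end{aligned}
\end{equation}
The last term is handled by the next lemma.

\begin{lemm}\label{diss}
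Let $\omega=1$ if $H\le1$, and $\omega=\chi_{2R}$ if $H>1$. Then
$$
\cJ:=\iiint B\,m^2(\eta'-\eta)^2\,\bar\omega\lesssim R^5(D+H).
$$
\end{lemm}

\begin{proof}
Put $E=\beta(f')-\beta(f)-\eta'(f'-f)$ and $\Theta=f\eta-\beta(f)$. The function $\Theta$ is bounded and supported in $A=\{f\ge1\}$. We claim that
\begin{equation}\label{2.10}
f(\eta'-\eta)^2\lesssim E .
\end{equation}
Indeed $E=\int_f^{f'}(\beta'(r)-\eta')dr\gtrsim(\eta'-\eta)^2$, because $\beta'$ is monotone and Lipschitz. This proves \eqref{2.10} for $f\le4$. For $f>4$ we have $\eta=0$ and $E\ge(f-2)\eta'$.

Next, $Q_\omega=\iiint Bff_*(\eta'\omega'-\eta\omega)$ and
$$
f(\eta'\omega'-\eta\omega)=E\omega'+\beta(f)(\omega'-\omega)+(\Theta\omega)'-\Theta\omega .
$$
By symmetry $\bar\omega$ may be replaced by $\omega'$ in $\cJ$. So \eqref{2.10} and \eqref{2.6} show that $\cJ$ is finite and that
\begin{equation}\label{2.11}
\cJ\lesssim|Q_\omega|+\iint f_*\Big|\int B(\omega'-\omega)d\sigma\Big|\,dvdv_*+\iint|z|^\gamma f_*\,\omega\one_A(v)\,dvdv_* .
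\end{equation}

Suppose that $H\le1$. The second term of \eqref{2.11} vanishes, and $|Q_1|\lesssim D+\sqrt{D\cJ}$ by \eqref{2.9}. In the third term we use $f_*\le2\mu_*+2h_*^2$ and $\int_A\la v\ra^2\lesssim H$, which bound it by a multiple of
$$
H+\int h_*^2\big(1+H\la v_*\ra^2\big)dv_*\lesssim H .
$$
Hence $\cJ\lesssim D+H$.

Suppose that $H>1$. Where $|v'-v|\le1$ we expand $\omega$ to second order. The azimuthal mean of $v'-v$ is $-z\sin^2(\theta/2)$, and $|z|\theta^2\le\theta^2+|z|^2\theta^2$. By \eqref{2.4} and \eqref{2.7}, the last two terms of \eqref{2.11} are therefore bounded by $CR^5\int\la v\ra^2f\lesssim R^5H$. Since $m\bar\eta\lesssim\sqrt{f_*}+\sqrt{f'_*}$, \eqref{2.9} and \eqref{2.7} give
$$
|Q_\omega|\lesssim D+\sqrt{R^5DH}+\sqrt{D\cJ}.
$$
Thus $\cJ\lesssim D+R^5H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $\|\varphi\|_{C^2}=1$. The first term of \eqref{2.9} is $O(D)$. The third is $O(\sqrt{D\cJ})$, because $\bar\varphi^2\le\bar\omega$. To compare the second term with $\ell_\varphi$ we use
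\begin{equation}\label{2.12}
|m\bar\eta-\sqrt{\mu\mu_*}|\lesssim|h_*|+|h'_*|+\sqrt{\mu_*}\,|h|+\sqrt{\mu'_*}\,|h'| .
\end{equation}
If $f,f'\le1$, then $\bar\eta=1$, and \eqref{2.12} follows from $\sqrt{ff_*}-\sqrt{\mu\mu_*}=\sqrt f\,h_*+\sqrt{\mu_*}\,h$ and the same identity with primes. If $f>1$, then $h\ge1/2$, so that $\sqrt{\mu\mu_*}\lesssim\sqrt{\mu_*}\,|h|$. In any case
$$
m\eta\lesssim|h_*|+\sqrt{\mu_*}\,|h|+\sqrt{\mu\mu_*},\qquad m\eta'\lesssim|h'_*|+\sqrt{\mu'_*}\,|h'|+\sqrt{\mu\mu_*}.
$$
This proves \eqref{2.12} for $f>1$, and the case $f'>1$ is symmetric.

By \eqref{2.12}, \eqref{2.4} and \eqref{2.7},
$$
\iiint B\,|m\bar\eta-\sqrt{\mu\mu_*}|^2(\varphi'-\varphi)^2\lesssim\iiint B(h_*^2+\mu_*h^2)(\varphi'-\varphi)^2\lesssim R^5\int\la v\ra^2h^2 .
$$
We conclude by the Cauchy--Schwarz inequality, \eqref{2.3} and Lemma \ref{diss}.
\end{proof}

\subsection{Coercivity estimates}
We start from the identity
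\begin{equation}\label{2.13}
\sqrt{\mu\mu_*}\,\big[h/\sqrt\mu\,\big]=q-(h'h'_*-hh_*),
\end{equation}
whose last term has norm $O(\|h\|^2)$ in $L^2(d\sigma dv_*dv)$.

\begin{lemm}\label{micro}
If the polynomial $p$ is orthogonal to $\cN$ in $L^2(\mu\,dv)$, then
$$
\Big|\int h\sqrt\mu\,p\,dv\Big|\lesssim\sqrt{D_0}+\|h\|^2 .
$$
\end{lemm}

\begin{proof}
Let $Lp=-\iint_{\theta\le\pi/2}\mu_*[p]\,d\sigma dv_*$. Since $[p]$ is even in $\sigma$, this is half of the integral over the whole sphere. So $L$ preserves the polynomials of degree at most $n$. It is symmetric in $L^2(\mu\,dv)$ and its kernel is $\cN$. Hence $p=L\tilde p$ for a polynomial $\tilde p$, and
$$
\int h\sqrt\mu\,p\,dv=\frac14\iiint_{\theta\le\pi/2}\mu\mu_*\,[h/\sqrt\mu\,]\,[\tilde p].
$$
Now use \eqref{2.13} and the fact that $(1+|z|^{-\gamma})\mu\mu_*[\tilde p]^2$ is integrable.
\end{proof}

\begin{lemm}\label{tail}
If $\gamma\ge0$, then $\int_{|v|>R}h^2\,dv\lesssim D_0+R^{-2}H$.
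\end{lemm}

\begin{proof}
If $\|h\|>1/R$, then $H>R^{-2}$ and the claim follows from \eqref{2.3}. Otherwise we use the spectral gap of the linearized operator with the bounded kernel $\min\{1,|z|^\gamma\}$, see \cite{BM}. It says that the distance in $L^2$ from $h$ to $\sqrt\mu\,\cN$ is bounded by a multiple of the norm of the left hand side of \eqref{2.13}, taken with this weight. So this distance is $O(\sqrt{D_0}+\|h\|/R)$. The projection of $h$ on $\sqrt\mu\,\cN$ has norm $O(\|h\|/R)$ outside $B_R$.
\end{proof}

The next inequality holds however far $f$ is from $\mu$.

\begin{prop}\label{coer}
For all $R\ge1$ and $\varepsilon>0$ there are a constant $C$ and functions $\varphi_1,\dots,\varphi_J\in C_0^\infty(\RR^3)$, independent of $f$, such that
$$
\|h\|^2_{L^2(B_R)}\le C\Big(\sum_{j=1}^J\Big|\int g\varphi_j\,dv\Big|^2+D_0\Big)+\varepsilon H .
$$
\end{prop}

\begin{proof}
Let $(\varphi_j)$ be a sequence in $C^\infty_0$ which is dense in $L^2$. Suppose that $f_n$ violates the inequality with $C=J=n$, and put $a_n=\|h_n\|_{L^2(B_R)}>0$. Then
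$$
\|h_n\|^2\le H(f_n)\le a_n^2/\varepsilon,\qquad D_0(f_n)=o(a_n^2),\qquad g_n/a_n\rightharpoonup0\ \text{ in }L^2 .
$$
By \eqref{2.1}, $a_n^2\le K|B_R|+1+a_n^2/(\varepsilon\log K)$ for every $K>1$. So $a_n$ is bounded, and we may assume that $a_n\to a\ge0$.

Choose a smooth nonzero kernel $0\le B_0\le b_0|z|^\gamma$, depending only on $|z|$ and $\theta$ and supported in $1\le|z|\le2$, $\pi/8\le\theta\le3\pi/8$. Let $Q_0$ be its collision operator, $Q_0^+$ the gain part and $A_0=\int B_0\,d\sigma$. Since $Q_0(\sqrt\mu,\sqrt\mu)=0$,
\begin{equation}\label{2.14}
h\,(A_0*\sqrt f)=Q_0^+(h,\sqrt f)+Q_0^+(\sqrt\mu,h)-\sqrt\mu\,(A_0*h)-Q_0(\sqrt f,\sqrt f).
\end{equation}
The last term has norm $O(\sqrt{D_0})$ in $L^2$. For such kernels Lions \cite[Theorem IV.1]{Li1} proved that $\|Q_0^+(F,G)\|_{H^1}\lesssim\|F\|_{L^1}\|G\|_{L^2}$, and on $B_R$ only the values of $F$ and $G$ on $B_{R+2}$ matter. So for $f=f_n$ the other three terms on the right of \eqref{2.14} are $O(a_n)$ in $H^1(B_R)$.

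The functions $A_0*\sqrt{f_n}$ are bounded in $C^1(B_R)$. They are bounded below on $B_R$ for large $n$, because $\sqrt{f_n}\gtrsim\beta(f_n)=\mu+g_n$ and $g_n\rightharpoonup0$. Hence a subsequence of $h_n/a_n$ converges in $L^2(B_R)$ and a.e.\ to a function $e$ of norm one.

On $B_R$, the sequence $g_n/a_n$ then converges a.e.\ to $2\sqrt\mu\,e$ if $a=0$, and to $\{\beta((\sqrt\mu+ae)^2)-\mu\}/a$ if $a>0$. This limit must vanish. Since $\beta(r)=\mu$ only for $r=\mu$, and $\sqrt\mu+ae\ge0$, we get $e=0$, a contradiction.
\end{proof}

\subsection{A convexity estimate}
This estimate will turn convergence in time average into convergence at every time. For a weight $\varpi(v)$ put
$$
\cG=\sqrt{w^2+\varpi^2}-\varpi\sim\min\{|w|,w^2/\varpi\}.
$$

\begin{prop}\label{convex}
{\rm1)} If $\varpi=\la v\ra^{-6}$, then
$$
\int(\partial_w\cG-1)Q(f,f)\,dv+\int\la v\ra\,\cG\,dv\lesssim R^2\|h\|^2_{L^2(B_R)}+R^{k-2}H .
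$$
{\rm2)} If $\gamma\ge0$ and $\varpi=\mu$, then $\cG\sim h^2$ and
$$
\int(\partial_w\cG-1)Q(f,f)\,dv\lesssim R^2\|h\|^2+R^{k-2}H .
$$
\end{prop}

\begin{proof}
The function $\tilde\cG=\cG-w$ is convex and homogeneous of degree one in $(w,\varpi)$. Moreover $|\tilde\cG|+f|\partial_w\tilde\cG|\lesssim\varpi$, so all the integrals below converge. Convexity gives $w'\partial_w\tilde\cG+\varpi'\partial_\varpi\tilde\cG\le\tilde\cG'$, with equality if the primes are removed. Therefore
$$
\partial_w\tilde\cG\;Q(f,w)+\partial_\varpi\tilde\cG\;Q(f,\varpi)\le Q(f,\tilde\cG).
$$
The integrals of $Q(f,\tilde\cG)$ and of $Q(f,\mu)=Q(w,\mu)$ vanish. With $Y=\min\{1,|w|/\varpi\}$ we have $|\partial_w\cG|\le Y$ and $|\partial_\varpi\cG|\le Y^2$. Hence
\begin{equation}\label{2.15}
\int(\partial_w\cG-1)Q(f,f)\le\int Y|Q(w,\mu)|+\int Y^2|Q(f,\varpi)| .
\end{equation}

Let $F$ be $\mu$ or $\la v\ra^{-6}$. By \eqref{2.5}, $Q(G,F)(v)=\int G(u)K_F(v,u)du$, where
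$$
K_F(v,u)=|v-u|^\gamma\int_0^{\pi/2}\!\!\int_0^{2\pi}\tilde b\sin\theta\,\Big(\frac{F(v+y)}{\cos^{3+\gamma}(\theta/2)}-F(v)\Big)d\vartheta d\theta .
$$
Where $|y|\le1$ we expand $F$ to second order, and the linear term cancels. Where $|y|>1$ we treat the two terms separately; by \eqref{2.5} they have comparable integrals in $v$, both $O(\la u\ra^k)$. Conservation of energy gives $|v|^2\le|v+y|^2+|u|^2$. With \eqref{2.4} we obtain
\begin{equation}\label{2.16}
\int|K_F(v,u)|\,dv\lesssim\la u\ra^k,\qquad|K_F(v,u)|\lesssim\la u\ra^6\la v\ra^{-6}\Psi(v-u).
\end{equation}

1) In \eqref{2.15} write $f=\mu+w$. For $u\in W$ use $Y\le1$ and $|w|\lesssim h^2$. For $u\notin W$, \eqref{2.2} gives $Y(v)|w(u)|\lesssim e^{-|u|^2/5}(Y(v)^2+h(u)^2)$. Since $Y^2\varpi\lesssim\cG$, \eqref{2.16} bounds the right hand side of \eqref{2.15} by a multiple of
$$
\int\la v\ra^k\cG+\int e^{-|v|^2/8}h^2+\int_W\la v\ra^kh^2 .
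$$
On $W$ we have $\cG\lesssim h^2$, and off $W$ we have $\la v\ra^k\cG\lesssim\la v\ra^8w^2\lesssim e^{-|v|^2/8}h^2$. We split the integrals at $|v|=R$ and use \eqref{2.2}.

2) Now $Q(f,\varpi)=Q(w,\mu)$, and the set $u\in W$ is treated as before. The partner $u$ leaves the collision with velocity $u+y$, and $|y|\le|v+y-u|/\sqrt2$. This implies $|u|^2\le18(|u+y|^2+|v+y|^2)$, and so
$$
|v|^2=|v+y|^2+|u|^2-|u+y|^2\le\tfrac32|v+y|^2+\tfrac{35}{36}|u|^2 .
$$
Using also $|v|^2\le|v+y|^2+|u|^2$, we get
$$
\mu(v+y)\mu(v)^{-1/2}\lesssim e^{-|v+y|^2/8}e^{(1/4-1/144)|u|^2}\le e^{-\delta|v|^2}e^{(1/4-1/144+\delta)|u|^2}.
$$
The loss term and the part $|y|\le1$ of $K_\mu$ are $O(\Psi(v-u)\mu(v)^{3/4})$, and $\Psi$ is locally bounded because $\gamma\ge0$. Hence $\|\mu^{-1/2}K_\mu(\cdot,u)\|\lesssim e^{(1/4-1/200)|u|^2}$. Finally $Y\sqrt\mu\lesssim|h|$, and $|w(u)|\lesssim|h(u)|e^{-(1/4-\delta/2)|u|^2}$ off $W$. So the set $u\notin W$ contributes $O(\|h\|^2)$.
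\end{proof}

\section{Decay of long waves}\label{S3}

From now on $f$ is an entropy solution and $f_n$ is the sequence of Definition \ref{def}. By Fatou's lemma and the weak continuity of $f$,
\begin{equation}\label{3.1}
\sup_{t\ge0}\int H(f(t))\,dx\le H_0,\qquad\int_0^\infty\!\!\int D_0(f)\,dxdt\le H_0 .
\end{equation}

\subsection{Equations for the fluctuation}
Let $H_n=H(f_n)$, and let $D_n=D(f_n)$ be computed with $b_n$. By \eqref{1.3}, the integrals of $D_n+\sqrt{D_nH_n}$ over $[j,j+1]\times\RR^3$ form a sequence in $j$ whose $\ell^2$ norm is bounded uniformly in $n$. Along a subsequence,
$$
D_n+\sqrt{D_nH_n}\rightharpoonup\fm\ \text{ as measures},\qquad\sqrt{D_n}\rightharpoonup\fs\ \text{ in }L^2(]0,\infty[\times\RR^3),
$$
and by lower semicontinuity
\begin{equation}\label{3.2}
\sum_{j\ge1}\Big(\fm([j,j+1]\times\RR^3)^2+\|\fs\|^2_{L^2([j,j+1]\times\RR^3)}\Big)<\infty .
\end{equation}

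Each $f_n$ satisfies $(\partial_t+v\cdot\nabla_x)\beta(f_n)=\beta'(f_n)Q(f_n,f_n)$, with the kernel $|z|^\gamma b_n$. We apply Proposition \ref{upper} and \eqref{2.8} at each $(t,x)$ and let $n\to\infty$. For $\Phi\in C_0^\infty(]0,\infty[\times\RR^3\times B_R)$ this gives
\begin{equation}\label{3.3}
\Big|\iiint g\,(\partial_t+v\cdot\nabla_x)\Phi\Big|\le C_R\iint\|\Phi(t,x,\cdot)\|_{C^2}\,(d\fm+\fs\,dtdx).
\end{equation}

We need a sharper form for polynomials. Set
$$
u_\varphi=\int g\varphi\,dv,\qquad M_p=2\int h\sqrt\mu\,p\,dv,\qquad r_p=u_{p\chi_R}-M_p .
$$
If $p$ has degree at most four, \eqref{2.1} shows that
\begin{equation}\label{3.4}
|r_p|\lesssim R^4\|h\|^2+e^{-R^2/32}\|h\| .
\end{equation}
Let $\cP$ be the space of polynomials of degree at most three. For $p\in\cP$ we may assume that $\ell_p$, evaluated at $f_n$, has a weak limit $s_p\in L^2(]0,\infty[\times\RR^3)$. This limit is linear in $p$, does not depend on $R$, and vanishes for $p\in\cN$. Proposition \ref{upper} and \eqref{2.8} yield
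\begin{equation}\label{3.5}
\partial_tu_{p\chi_R}+\operatorname{div}_xu_{vp\chi_R}=s_p+e_p,\qquad|e_p|\lesssim R^7\fm+e^{-R^2/32}\fs ,
\end{equation}
where $e_p$ is a measure. For $p\in\cN$ these are the approximate conservation laws.

\subsection{Damping of the low frequencies}
Let $\xi$ be the variable dual to $x$, and let $S_\kappa$ be the Fourier multiplier $\chi(\xi/\kappa)$. The numbers $\kappa$ and $\lambda$ will always be powers of two.

\begin{prop}\label{low}
For $p\in\cN$ and $\kappa\le1/2$,
$$
\operatorname*{ess\,lim\,sup}_{t\to\infty}\|S_\kappa M_p(t)\|^2_{L^2(\RR^3_x)}\lesssim\kappa^{1/2}.
$$
\end{prop}

\begin{proof}
Give $\cP$ the scalar product of $L^2(\mu\,dv)$, and let $\Pi$ be the orthogonal projection on $\cN$. For $p\in\cP$ write $v_ip=A_ip+p_i$, with $A_ip\in\cP$ and $p_i\perp\cP$. The operators $A_i$ are symmetric, and $p_i=0$ if $p\in\cN$. Define $X(t,x)\in\cP$ by $(X,p)=u_{p\chi_R}$. We add $(I-\Pi)X$ to both sides of \eqref{3.5} and obtain
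\begin{equation}\label{3.6}
\partial_tX+\sum_iA_i\partial_{x_i}X+(I-\Pi)X=F+e,
\end{equation}
where
$$
(F,p)=s_p-\sum_i\partial_{x_i}(M_{p_i}+r_{p_i})+M_{(I-\Pi)p}+r_{(I-\Pi)p}.
$$
In particular $\Pi F=0$.

Consider first the ordinary differential equation
\begin{equation}\label{3.7}
Z'+iA(\xi)Z+(I-\Pi)Z=G,\qquad A(\xi)=\sum_i\xi_iA_i,\quad\Pi G=0,\quad0<|\xi|\le1 .
\end{equation}
For $p\in\cN$ we have $A(\xi)p=(\xi\cdot v)p$, so no eigenvector of $A(\xi)$ lies in $\cN$. By the theorem of Shizuta and Kawashima \cite[Theorem 1.1]{SK}, there are real skew-symmetric matrices $K(\omega)$, smooth in $\omega\in\mathbb S^2$, such that
$$
\operatorname{Re}(K(\omega)A(\omega)Z,Z)+|(I-\Pi)Z|^2\ge c|Z|^2 .
$$
Take $\omega=\xi/|\xi|$ and $\cE=|Z|^2-\varepsilon|\xi|(iK(\omega)Z,Z)$. With $Z^\perp=(I-\Pi)Z$,
$$
\cE'\le-2|Z^\perp|^2-2\varepsilon|\xi|^2\big(c|Z|^2-|Z^\perp|^2\big)+C\varepsilon|\xi|\big(|Z^\perp|+|G|\big)|Z|+2|G||Z^\perp| .
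$$
For small $\varepsilon$ this gives $\cE\sim|Z|^2$ and, with another $c>0$,
\begin{equation}\label{3.8}
\cE'+c|\xi|^2\cE\lesssim|G|^2 .
\end{equation}
In particular the propagator of \eqref{3.7} is $O(e^{-c|\xi|^2t/2})$.

Now fix $\lambda\le1/2$, and let $\|\cdot\|_\lambda$ be the $L^2$ norm of the Fourier transform on $\lambda/2<|\xi|\le\lambda$. It is bounded by $C\lambda^{3/2}$ times the $L^1$ norm. Choose $R$ so that $e^{-R^2/32}=\lambda^2$. Then $R^7\lesssim\lambda^{-1/4}$, and \eqref{3.4} and \eqref{3.1} give $\|r_p(t)\|_\lambda\lesssim\lambda^{5/4}$.

The moments $M_p$ which occur in $F$ all have $p\perp\cN$. By Lemma \ref{micro}, each of them is the sum of a function bounded by $C\sqrt{D_0}$ and a function bounded in $L^\infty_tL^1_x$. Hence
$$
\|F(t)\|_\lambda\lesssim\|N(t)\|_\lambda+\lambda^{5/4},
$$
where $N$ is a finite family of functions in $L^2(]0,\infty[\times\RR^3)$ which does not depend on $\lambda$.

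By \eqref{3.5} and \eqref{3.2}, $e$ is a measure in $t$ whose total variation on $[j,j+1]$, for the norm $\|\cdot\|_\lambda$, is at most $\lambda^{5/4}d_j$, with a fixed sequence $(d_j)\in\ell^2$. Its contribution to Duhamel's formula for \eqref{3.6} is thus bounded by
$$
C\lambda^{5/4}\sum_{j\le t}e^{-c\lambda^2(t-j)}d_j\lesssim\lambda^{5/4}\lambda^{-1}=\lambda^{1/4}.
$$
This is where we use that the dimension is three. We apply \eqref{3.8} to the rest of $X$. For $p\in\cN$ and almost all $t>t_0>1$ we get
$$
\|M_p(t)\|_\lambda^2\lesssim e^{-c\lambda^2(t-t_0)}\|M(t_0)\|^2_\lambda+\int_{t_0}^te^{-c\lambda^2(t-\tau)}\|N(\tau)\|^2_\lambda\,d\tau+\lambda^{1/2},
$$
where $M$ is the family of the $M_p$ for $p$ in a basis of $\cP$. Fix a time $t_0$ which is admissible for all $\lambda$, and sum over $\lambda\le\kappa$. Since $M(t_0)\in L^2_x$ and $N\in L^2_{t,x}$, the first two sums tend to zero as $t\to\infty$, by dominated convergence.
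\end{proof}

\begin{coro}\label{lowc}
For every $\varphi\in C^\infty_0(\RR^3)$,
$$
\lim_{\kappa\to0}\limsup_{T\to\infty}\int_T^{T+1}\|S_\kappa u_\varphi(t)\|^2_{L^2_x}\,dt=0 .
$$
\end{coro}

\begin{proof}
Given $\varepsilon>0$, choose polynomials $p_0\in\cN$ and $p\perp\cN$ such that $\|(\varphi-p_0-p)\sqrt\mu\|\le\varepsilon$. By \eqref{2.1} and Lemma \ref{micro},
$$
|u_\varphi-M_{p_0}|\le2\varepsilon\|h\|+C_\varepsilon\big(\sqrt{D_0}+\|h\|^2\big).
$$
The operator $S_\kappa$ maps $L^1$ to $L^2$ with norm $O(\kappa^{3/2})$. By \eqref{3.1} and Proposition \ref{low}, the limit superior as $\kappa\to0$ is $O(\varepsilon^2)$.
\end{proof}

\section{Decay of short waves}\label{S4}

Fix $\varphi\in C_0^\infty(\RR^3)$. We compare $u_\varphi$ with the result of free transport during a time $\tau$,
$$
u^\tau_\varphi(t,x)=\int g(t-\tau,x-\tau v,v)\varphi(v)\,dv .
$$
Let $\Delta_\lambda=S_\lambda-S_{\lambda/2}$ and $\Gamma_\lambda(x)=\lambda^3\la\lambda x\ra^{-4}$.

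\begin{lemm}\label{free}
Let $\mathcal O$ be $S_\lambda$ or $\Delta_\lambda$. For almost all $t>\tau>0$ we have, pointwise in $x$,
$$
|\mathcal O(u_\varphi-u_\varphi^\tau)(t)|\lesssim(1+\lambda\tau)^6\;\Gamma_\lambda*_x\int_{[t-\tau,t]}(d\fm+\fs\,dt').
$$
\end{lemm}

\begin{proof}
Let $\phi\in C^\infty_0(\RR^3_x)$. In \eqref{3.3} take
$$
\Phi(t',x,v)=\one_{[t-\tau,t]}(t')\,(\mathcal O^*\phi)(x+(t-t')v)\,\varphi(v),
$$
which is admissible by approximation for almost all $t$ and $\tau$. The left hand side becomes $|\int\phi\,\mathcal O(u_\varphi-u_\varphi^\tau)(t)\,dx|$. The kernel of $\mathcal O$ is a dilated Schwartz function, and $\Gamma_\lambda(x+y)\lesssim(1+\lambda|y|)^4\Gamma_\lambda(x)$. Hence $\|\Phi(t',x,\cdot)\|_{C^2}\lesssim(1+\lambda\tau)^6(\Gamma_\lambda*|\phi|)(x)$.
\end{proof}

\begin{lemm}\label{aver}
If $\kappa>0$, $\Lambda\ge1$ and $L\ge\Lambda/\kappa$, then
$$
\limsup_{T\to\infty}\frac1L\int_T^{T+L}\|(1-S_\kappa)u_\varphi(t)\|^2_{L^2_x}\,dt\le C_\varphi\Lambda^{-1},
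$$
where $C_\varphi$ does not depend on $\kappa$, $\Lambda$ or $L$.
\end{lemm}

\begin{proof}
Let $\varrho\in C^\infty_0(]0,1[)$ be nonnegative with integral one. For $\lambda>\kappa$ put
$$
G_\lambda=\int\varrho(\tau)\,\Delta_\lambda u_\varphi^{\Lambda\tau/\lambda}\,d\tau .
$$
For $t\in[T,T+L]$ this depends only on $g_T=g\one_{[T-L,T+L]}(t)$, so we replace $g$ by $g_T$. We take the Fourier transform in $(t,x)$, with dual variables $(\xi_0,\xi)$. Since $|\xi|\sim\lambda$ on the support,
$$
|\hat G_\lambda|^2\le\|\widehat{\Delta_\lambda g_T}\|^2\int\varphi^2\,\big|\hat\varrho\big(\Lambda(\xi_0+\xi\cdot v)/\lambda\big)\big|^2dv\lesssim\Lambda^{-1}\|\widehat{\Delta_\lambda g_T}\|^2 .
$$
By \eqref{2.1} and \eqref{3.1}, $G=\sum_{\lambda>\kappa}G_\lambda$ therefore satisfies $\|G\|^2_{L^2_{t,x}}\lesssim L/\Lambda$.

By Lemma \ref{free}, on $[T,T+L]\times\RR^3$ we have $\Delta_\lambda u_\varphi-G_\lambda=E^1_\lambda+E^2_\lambda$, where
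$$
\|E^1_\lambda\|_{L^1_{t,x}}+\|E^2_\lambda\|_{L^2_{t,x}}\lesssim\Lambda^7\lambda^{-1}\Big(\fm([T-L,T+L]\times\RR^3)+\|\fs\|_{L^2([T-L,T+L]\times\RR^3)}\Big).
$$
The sum over $\lambda>\kappa$ converges, and it tends to zero as $T\to\infty$ by \eqref{3.2}. The function $U=(1-S_\kappa)u_\varphi$ is bounded in $L^\infty_{t,x}$ and in $L^\infty_tL^2_x$. Taking its scalar product with $U=G+\sum E^1_\lambda+\sum E^2_\lambda$ on $[T,T+L]\times\RR^3$ gives $\|U\|^2_{L^2}\le\|U\|_{L^2}\|G\|_{L^2}+o(1)$.
\end{proof}

We now combine the two ranges of frequencies.

\begin{prop}\label{mean}
Let $I_R(t)=\|h(t)\|^2_{L^2(\RR^3\times B_R)}$. For every $R\ge1$,
$$
\lim_{T\to\infty}\int_T^{T+1}I_R(t)\,dt=0 .
$$
\end{prop}

\begin{proof}
We first prove the weaker statement that, for every $R$,
\begin{equation}\label{4.1}
\lim_{L\to\infty}\limsup_{T\to\infty}\frac1L\int_T^{T+L}I_R(t)\,dt=0 .
\end{equation}
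Given $\varepsilon>0$, Proposition \ref{coer} and \eqref{3.1} provide $C$ and $\varphi_1,\dots,\varphi_J$ with
\begin{equation}\label{4.2}
I_R(t)\le C\sum_j\|u_{\varphi_j}(t)\|^2_{L^2_x}+C\int D_0\,dx+\varepsilon H_0 .
\end{equation}
The second term is integrable in time. By Corollary \ref{lowc} we can choose $\kappa$ so that the functions $S_\kappa u_{\varphi_j}$ contribute at most $\varepsilon$ to the limit superior. By Lemma \ref{aver} we can then choose $\Lambda$ so that the functions $(1-S_\kappa)u_{\varphi_j}$ contribute at most $\varepsilon$, for all $L\ge\Lambda/\kappa$. This proves \eqref{4.1}.

Next let $\varphi\in C_0^\infty(B_{R'})$, and let $\Lambda\ge1$ be a power of two. We have $\|u^\tau_\varphi(t)\|^2_{L^2_x}\lesssim I_{R'}(t-\tau)$, with a constant independent of $\tau$. We apply Lemma \ref{free} with $\mathcal O=S_\Lambda$ and average over $\tau\in\,]0,L[$. By \eqref{3.2}, for fixed $\Lambda$ and $L$,
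$$
\|S_\Lambda u_\varphi(t)\|^2_{L^2_x}\le\frac{C_\varphi}L\int_{t-L}^tI_{R'}(t')\,dt'+o(1)\qquad\text{as }t\to\infty ,
$$
for almost every $t$. Letting $L\to\infty$ and using \eqref{4.1}, we see that the left hand side tends to zero. Lemma \ref{aver} with $\kappa=\Lambda$ and $L=1$ now gives
$$
\limsup_{T\to\infty}\int_T^{T+1}\|u_\varphi(t)\|^2_{L^2_x}\,dt\lesssim\Lambda^{-1}.
$$
Since $\Lambda$ is arbitrary, this limit is zero. We conclude by using \eqref{4.2} again.
\end{proof}

\section{Return to equilibrium}\label{S5}

Let $\cG$ be as in Proposition \ref{convex}, evaluated at $f_n$. A renormalized solution is absolutely continuous along almost every characteristic, and $\mu$ and $\varpi$ are constant along characteristics. So $(\partial_t+v\cdot\nabla_x)(\cG-w)=(\partial_w\cG-1)Q(f_n,f_n)$. The right hand side is integrable in $v$, locally in $(t,x)$, because $f_n|\partial_w\cG-1|\lesssim\varpi$ and $f'f'_*\le2ff_*+2q^2$. Adding the conservation of mass, we get
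\begin{equation}\label{5.1}
\partial_t\int\cG\,dv+\operatorname{div}_x\int v\,\cG\,dv=\int(\partial_w\cG-1)Q(f_n,f_n)\,dv .
\end{equation}
We shall integrate \eqref{5.1} over $t'\in[t-1,t]$ and $x\in\RR^3$, against the function $(t'-t+1)\chi(x/N)$.

\subsection{General potentials}
Take $\varpi=\la v\ra^{-6}$. By the first part of Proposition \ref{convex} and \eqref{1.3}, for almost every $t>1$,
$$
\iint\cG(f_n(t))\chi(x/N)\,dxdv\lesssim R^2\int_{t-1}^t\|h_n\|^2_{L^2(B_N\times B_R)}\,dt'+R^{k-2}H_0 ,
$$
uniformly in $N\ge1$. Since $|h_n-h|^2\le|f_n-f|$, we have $h_n\to h$ in $L^2_{loc}$. We let $n\to\infty$ and then $N\to\infty$, and obtain
\begin{equation}\label{5.2}
\iint\cG(f(t))\,dxdv\lesssim R^2\int_{t-1}^tI_R(t')\,dt'+R^{k-2}H_0 .
\end{equation}
This holds for every $t>1$, because $f$ is weakly continuous and $\cG$ is convex in $f$.

Recall that $k<2$. By Proposition \ref{mean}, letting $t\to\infty$ and then $R\to\infty$, the left hand side of \eqref{5.2} tends to zero. On each ball $B_R$ we have $h^2\le\min\{|w|,w^2/\mu\}\le C_R\,\cG$. Hence $I_R(t)\to0$ for every $R$. Since
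$$
\|\la v\ra^{-a}h(t)\|^2_{L^2(\RR^6)}\le I_R(t)+R^{-2a}H_0,
$$
the first assertion of Theorem \ref{main} follows.

For the second, take $w_1=w\one_{W^c}$ and $w_2=w\one_W$. By \eqref{2.2},
$$
e^{|v|^2/8}|w_1|\lesssim\la v\ra^{-1}|h|,\qquad\|\la v\ra^\ell w_2(t)\|_{L^1(\RR^6)}\lesssim R^2I_R(t)+R^{\ell-2}H_0 .
$$
This completes the proof of part 1).

\subsection{Hard potentials and Maxwellian molecules}
Let $\gamma\ge0$. By Lemma \ref{tail}, \eqref{3.1} and Proposition \ref{mean},
\begin{equation}\label{5.3}
\lim_{t\to\infty}\int_{t-1}^t\|h(t')\|^2_{L^2(\RR^6)}\,dt'=0 .
\end{equation}
Take $\varpi=\mu$ in \eqref{5.1}, so that $\cG\sim h^2$. By \eqref{2.3} with $R=N^{1/4}$, the flux term is bounded by
$$
\frac CN\big(N^{1/2}H_0+N^3e^{-\sqrt N/4}\big),
$$
which tends to zero as $N\to\infty$, uniformly in $n$. By \eqref{2.3} again, $h_n\to h$ in $L^2([t-1,t]\times B_N\times\RR^3)$. The second part of Proposition \ref{convex} therefore gives, as above,
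$$
\|h(t)\|^2_{L^2(\RR^6)}\lesssim R^2\int_{t-1}^t\|h(t')\|^2_{L^2(\RR^6)}\,dt'+R^{k-2}H_0 .
$$
Together with \eqref{5.3} this proves part 2), and Theorem \ref{main} is proved. \qed

\subsection{Absence of a rate}
We prove Proposition \ref{norate}. Let $\rho=\int f\,dv$ and $j=\int vw\,dv$. By \eqref{2.2}, the conservation of mass $\partial_t\rho+\operatorname{div}j=0$ passes to the limit, and $j$ is bounded in $L^1_x+L^2_x$ uniformly in time. Hence, for $\kappa\le1$,
$$
\|S_\kappa(\rho(t)-\rho(0))\|_{L^2}\lesssim\kappa t .
$$
On the other hand $\rho-1=2\int h\sqrt\mu\,dv+\|h\|^2$. Choosing $\kappa\sim t^{-2}$, we find for large $t$
$$
\|S_\kappa(\rho(0)-1)\|_{L^2}\le C_a\|\la v\ra^{-a}h(t)\|_{L^2(\RR^6)}+C/t .
$$
Take $f_0=\rho_0(x)\mu$, where $\rho_0-1$ is a small real function in $L^2$ whose Fourier transform is supported in $B_1$. Then $\rho_0$ is smooth, $|\rho_0-1|\le1/2$ and $H_0<\infty$. We can choose $\rho_0$ so that $\|S_\kappa(\rho_0-1)\|_{L^2}$ tends to zero as slowly as we wish when $\kappa\to0$. In particular we can make it larger than $\sqrt{\epsilon(t)}+t^{-1/2}$ for large $t$. This proves the proposition. \qed

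\end{document}
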